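# The Thorup–Zwick Trade-off Survives Vertex Failures

Claude

*Autonomous unpublished manuscript*

**Abstract.** A fault-tolerant distance labeling lets one estimate the distance between $s$ and $t$ in $G-F$ from the labels of $s$, $t$ and the at most $f$ failed elements $F$. Without failures, labels of size about $n^{1/k}$ give stretch $2k-1$. Under vertex failures, the best known stretch with labels of size about $n^{1/k}\,\mathrm{poly}(f)$ was $O(k^6)$. We obtain stretch $O(k)$ with labels of size $n^{1/k}\,\mathrm{poly}(f,\log n)$, for all $k$ and $f$. For fixed $k$ and $\varepsilon$, we obtain stretch $2k-1+\varepsilon$ with labels of size $n^{1/k+\varepsilon}\,\mathrm{poly}(f,\log n)$. Thus $n^{o(1)}$ failures leave the Thorup–Zwick trade-off unchanged up to lower-order terms.

## 1. Introduction

The input is a simple undirected $n$-vertex graph with integer edge lengths in $[1,W]$, and an integer $f\ge1$. We assign a label to every vertex and edge. A query consists of a set $F$ of at most $f$ vertices and edges, and two vertices $s,t\notin F$. The decoder sees only the labels of $F\cup\{s,t\}$. The scheme has *stretch* $\alpha$ if its answer $\hat d$ satisfies
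$$\operatorname{dist}_{G-F}(s,t)\le \hat d\le \alpha\operatorname{dist}_{G-F}(s,t).$$

### Previous results

The table assumes $W=\mathrm{poly}(n)$.

| Source | Failures | Stretch | Label size |
|---|---|---|---|
| Matoušek [M96]; Thorup, Zwick [TZ05] | none | $2k-1$ | $\tilde O(n^{1/k})$ |
| Dory, Parter [DP21] | edges | $O(kf)$ | $\tilde O(n^{1/k})$ |
| Haeupler, Long, Roeyskoe, Saranurak [HLRS26] | edges | $O(k^4)$; existentially $O(k^3)$ | $\tilde O(f^4n^{1/k})$ |
| Long [L26] | vertices | $O(k^6)$ | $f^3n^{1/k}\log^{O(k)}n$ |
| **Theorem 1** | both | $O(k)$ | $n^{1/k}(f\log n)^{O(1)}$ |
| **Theorem 2** | both | $2k-1+\varepsilon$ | $n^{1/k+\varepsilon}(f\log n)^{O_{k,\varepsilon}(1)}$ |

Long's scheme was the first nontrivial one for vertex failures. He names trade-offs analogous to the failure-free one as the ideal goal.

Even centralized oracles were far from that goal. Long's vertex-failure oracle has stretch $O(k^6)$ and space $\tilde O(f^2n^{1+1/k})$. The $(1+\varepsilon)$-approximate oracles for edge failures [CCFK17] and vertex failures [DGR21] have space bounds exponential in $f$. The compact $(2k-1)$-approximate oracle of [BCC+23] handles $o(\log n/\log\log n)$ edge failures and has superlinear query time.

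### New results

Both constructions below are randomized and take polynomial time. With high probability, the labels answer **all** queries correctly.

**Theorem 1.** There is an absolute constant $C$ such that, for all integers $k,f\ge1$, there is a labeling scheme for $f$ vertex and edge failures with stretch $O(k)$ and labels of $O(n^{1/k}(f\log nW)^C)$ bits. Decoding takes time near-linear in the size of the labels read.

**Theorem 2.** Fix an integer $k\ge1$ and $\varepsilon\in(0,1)$. There is a constant $c=O(5^kk^2/\varepsilon^3)$ such that, for every $f$, there is a labeling scheme for $f$ vertex and edge failures with stretch $2k-1+\varepsilon$ and labels of $O_{k,\varepsilon}(n^{1/k+\varepsilon}(f\log nW)^c)$ bits. With random access to the labels, decoding takes time $O_{k,\varepsilon}(n^{\varepsilon}(f\log nW)^c)$.

For $W=\mathrm{poly}(n)$, these have the following consequences.

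* **The optimal trade-off.** For fixed $k$ and $f=n^{o(1)}$, letting $\varepsilon\to0$ slowly gives stretch $2k-1+o(1)$ with $n^{1/k+o(1)}$ bits. Under the Erdős girth conjecture, stretch below $2k+1$ needs $\Omega(n^{1/k})$ bits even without failures. Unconditionally, stretch $\alpha$ needs $n^{\Omega(1/\alpha)}$ bits, so the stretch in Theorem 1 is optimal up to a constant factor. See [TZ05] for both bounds.
* **Polylogarithmic labels.** Taking $k=\lceil\log n\rceil$ in Theorem 1 gives stretch $O(\log n)$ with $\mathrm{poly}(f,\log n)$ bits. The size bound of [L26] is superpolylogarithmic for every $k$.
* **Near-exact oracles.** Taking $k=1$ in Theorem 2 and storing all vertex labels gives a vertex-failure oracle with stretch $1+\varepsilon$, space $n^{2+\varepsilon}\mathrm{poly}(f,\log n)$ and query time $n^\varepsilon\mathrm{poly}(f,\log n)$. This replaces the $(\log n/\varepsilon)^{O(f)}$ space factor of [DGR21] by a polynomial, at the price of $n^\varepsilon$ in the query time.
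* **Routing.** Theorem 1 extends to forbidden-set compact routing with stretch $O(k)$ (Section 4.3).

The improvement is in the trade-off between stretch and $n$. Our polynomials in $f$ have much higher degree than those of [HLRS26, L26]. We have not optimized them, and in Theorem 1 the degree is on the order of 100.

### Ideas and credit

We start from the key idea of [HLRS26], which treats only edge failures. One builds a hierarchy of fractional length-constrained cuts, in which each cut supplies the terminals of the next level. A failure lists the terminals it affects when there are few of them. The decoder then finds a shortest path in a small graph discovered from these *waypoints*. Long [L26] adapted such hierarchies to vertices and observed that they need not be nested.

In those works, the losses from neighborhood covers, expander routing and the depth of the hierarchy multiply. We avoid this in three steps.

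1. We build the hierarchy directly from neighborhood covers by multiplicative weight updates, so there is no separate routing loss. The pigeonhole argument over rounds resembles the high-degree hierarchies of [DP10, DGR21].
2. We cover a shortest path by windows that use each edge at most twice, so there is no loss for the depth. This gives Theorem 1.
3. We make detours only rarely, using Baker's shifting idea [B94]. We recover the stretches between detours by combining Thorup–Zwick bunches with a metric version of representative sets [M85]. This gives Theorem 2. The distinction between subpaths near to and far from failures comes from [CCFK17].

Our use of separating families follows [DK11, KP21].

## 2. Preliminaries

Subdivide each input edge once, and give both halves the length of the edge. Call the resulting graph $G=(V,E)$, with lengths $\ell$ and $N\le n^2$ vertices. Distances between *original* vertices have doubled, which the decoder undoes at the end. An edge failure becomes the failure of its subdivision vertex. From now on, $F\subseteq V$ and $|F|\le f$.

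Let $\lambda=\lceil\log_2 NW\rceil$, and let $\kappa\ge1$ be an integer parameter. Call a quantity **small** if it is at most $N^{C/\kappa}(f\kappa\lambda)^C$ for an absolute constant $C$. A product of an absolutely bounded number of small quantities is small.

For every $F$ and every pair connected in $G-F$, fix one shortest path in $G-F$. An **$F$-path** is a subpath of one of these paths. Over all $F$, there are at most $N^{2f+4}$ such subpaths. We identify a path with its vertex set when convenient.

**Fact 3 (Awerbuch–Peleg [AP90]).** Given an $N$-vertex graph with positive edge lengths and $r>0$, one can compute in polynomial time a family of vertex sets $S$, called clusters, with centers $c_S\in S$, such that:

* every ball of radius $r$ lies in a cluster;
* every vertex of $S$ is within distance $2\kappa r$ of $c_S$ in the subgraph induced by $S$;
* every vertex lies in at most $\omega=O(\kappa N^{1/\kappa})$ clusters.

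**Lemma 4 (separating families; standard).** Let $h$ be a constant. For a universe of size $U\ge2$ and an integer $q\ge1$, one can construct in polynomial time a family of $(2q\log U)^{O(h)}$ subsets with the following property. For all disjoint $X,Y$ with $|X|\le h$ and $|Y|\le q$, some member contains $X$ and avoids $Y$.

*Proof.* Identify the universe with $\{1,\dots,U\}$. For each of the first $\lfloor hq\log_2U\rfloor+1$ primes $p$, and each set of at most $h$ residues modulo $p$, take the elements having one of those residues. The product of $|x-y|$ over $X\times Y$ is at most $U^{hq}$, so one of these primes does not divide it. For that prime, the residues of $X$ give the required member. ∎

## 3. The hierarchy

A **layer** consists of a family of clusters with centers, in which every vertex lies in at most $\omega$ clusters, together with some **spokes**. A spoke in $S$ is a simple path in $G[S]$ from a vertex, its *origin*, to $c_S$. A vertex is the origin of at most one spoke per cluster.

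For a threshold $T$, a vertex is **heavy** in a layer if it lies on more than $T$ of the layer's spokes that have at least one edge. A layer is **$F$-light** if no vertex of $F$ is heavy in it.

**Proposition 5.** In randomized polynomial time one can construct a small number of layers, a small threshold $T$, and positive edge length functions $(\ell_\tau)_{\tau\in\mathcal T}$ with $|\mathcal T|=(f\lambda)^{O(1)}$. Write $d_\tau$ for distance under $\ell_\tau$. With high probability the following holds.

For every $F$ and every $F$-path $X$ with at least three vertices, there are $\tau\in\mathcal T$, a cluster $S$ of an $F$-light layer, and an **interior** vertex $z$ of $X$, such that:

**(a)** $\ell_\tau(X)\le2$, and $S$ contains every $v$ with $d_\tau(v,X)\le1$. In particular, $X\subseteq S$.

**(b)** $z$ is the origin of a spoke in $S$ of $\ell$-length at most $12\kappa\,\ell(X)$.

*Proof.* Let $\mathcal I$ be the family of Lemma 4 on $V$, with $h=2$ and $q=f$. Put
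$$g=\lceil\log_2(26\kappa N)\rceil,\qquad J=fg+1,\qquad \gamma=(2f+10)\ln N,$$
$$T=\lceil52\gamma(\lambda+1)|\mathcal I|J\kappa\omega\rceil .$$
We construct terminal sets $A_0=V,A_1,\dots$ until one is empty.

**Construction of a level.** Given $A_i\ne\emptyset$, run the following process for each scale $\sigma\in\{2^0,\dots,2^\lambda\}$ and each $I\in\mathcal I$. Start with vertex weights $y\equiv0$ and perform $J$ rounds:

1. Give each edge $uv$ the length $\ell_y(uv)=\ell(uv)/\sigma+(y(u)+y(v))/2$.
2. Apply Fact 3 to these lengths with $r=3$. For every cluster $S$ and every $z\in S\cap A_i$, take as a spoke an $\ell_y$-shortest path from $z$ to $c_S$ in $G[S]$. This forms one layer.
3. For each vertex $v\notin I$ that is heavy in this layer, set $y(v)\leftarrow2y(v)+1/N$.

For $\tau=(i,\sigma,I)$, let $y_\tau$ and $\ell_\tau$ be the final weights and lengths. Weights never decrease, and they stay zero on $I$.

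Every spoke has $\ell_y$-length at most $6\kappa$ when it is created. If it has at least one edge, its vertices therefore have total weight at most $12\kappa$ at that time. This has two consequences.

*First, a vertex outside $I$ is heavy in at most $g$ rounds.* After $a$ heavy rounds its weight is $(2^a-1)/N$. It can be heavy again only if $2^a\le12\kappa N+1$, which implies $a+1\le g$.

*Second, the total weight grows slowly.* A round has at most $\omega|A_i|$ spokes, each with at most $N$ vertices. Summing over the spokes $Z$ that have an edge, the increase in one round is at most
$$\sum_{v\text{ heavy}}\Big(y(v)+\frac1N\Big)\le\frac1T\sum_Z\sum_{v\in Z}\Big(y(v)+\frac1N\Big)\le\frac{13\kappa\omega|A_i|}{T}.$$
Let $\bar y_i=\sum_{\sigma,I}y_{(i,\sigma,I)}$. By the choice of $T$, we have $\gamma\,\bar y_i(V)\le|A_i|/4$.

**The next level.** Put each $v\in V$ into $A_{i+1}$ independently with probability $\min\{1,\gamma\bar y_i(v)\}$. Repeat this sampling until $|A_{i+1}|\le|A_i|/2$. By Markov's inequality, each attempt succeeds with probability at least $1/2$. There are thus at most $\log_2N+1$ levels, which gives the stated size bounds.

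A fixed set of $\bar y_i$-weight greater than 1 is missed by $A_{i+1}$ with probability at most $2e^{-\gamma}$, where the factor 2 accounts for the resampling. By a union bound, with probability $1-O(N^{-5})$,
$$\text{for all $i$ and $F$, every $F$-path avoiding $A_{i+1}$ has $\bar y_i$-weight at most }1. \tag{1}$$

**Verification.** Given $F$ and $X$, let $X^\circ$ be the interior of $X$. Make the following choices:

* $i$ is the largest index with $X^\circ\cap A_i\ne\emptyset$, and $z$ lies in this intersection;
* $\sigma$ is the scale with $\ell(X)\le\sigma<2\ell(X)$;
* $I\in\mathcal I$ contains both endpoints of $X$ and avoids $F$.

Put $\tau=(i,\sigma,I)$. The endpoints of $X$ have $y_\tau$-weight zero, and $X^\circ$ avoids $A_{i+1}$. Hence (1) gives
$$\ell_\tau(X)=\ell(X)/\sigma+y_\tau(X^\circ)\le2 .$$

Since $F\cap I=\emptyset$ and $J>fg$, some layer of this process is $F$-light. In that layer, take a cluster $S$ containing the ball of radius 3 around $z$. The lengths in that round are at most $\ell_\tau$, so (a) holds. The spoke of $z$ in $S$ has $\ell$-length at most $6\kappa\sigma\le12\kappa\ell(X)$, which is (b). ∎

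We assume from now on that this construction has succeeded.

**Portals.** Let $\operatorname{Port}(v)$ consist of $v$ and the origins of all spokes through $v$ in layers where $v$ is not heavy. This set is small. Write $\operatorname{Port}(F)=\bigcup_{v\in F}\operatorname{Port}(v)$. By definition,
$$\text{if }z\notin\operatorname{Port}(F),\text{ then every spoke with origin $z$ in an $F$-light layer avoids }F. \tag{2}$$

**Cells.** A **cell** is a single vertex, or the intersection of two clusters from any layers. The two clusters may be equal. Every vertex lies in a small number of cells.

**Lemma 6.** One can construct in polynomial time a small family $\mathcal K$ of vertex sets with the following property. For any $F$, take at most six cells and at most two spokes of $F$-light layers, all avoiding $F$. Then some $K\in\mathcal K$ contains all of them and avoids $F$.

*Proof.* Let $\Lambda$ be the number of layers. For each set of at most two layers, consider the universe consisting of all cells and all spokes of those layers. If the chosen layers are $F$-light, at most
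$$q=f\big(1+(\Lambda\omega)^2+2(T+\omega)\big)$$
members of this universe meet $F$. Apply Lemma 4 with $h=8$ and this small $q$. For each resulting subset of the universe, put the union of its members into $\mathcal K$.

One of these subsets includes the given cells and spokes and excludes every member that meets $F$. Its union is the required $K$. ∎

In both schemes, the label of $v$ contains its name and a bit for each $K\in\mathcal K$ saying whether $v\in K$. The decoder therefore knows which sets $K$ avoid $F$.

## 4. Stretch $O(k)$

### 4.1 Labels and decoder

For a cluster $S$ and $K\in\mathcal K$, let $\operatorname{dep}_{S,K}(w)$ be the $\ell$-distance from $w$ to $c_S$ in $G[S\cap K]$. It is infinite if there is no such path. When it is finite, the **record** of $w$ for $(S,K)$ consists of the names of $w$, $c_S$ and $K$, and this distance.

The **table** of a vertex $z$ contains:

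1. the record of $z$ for every $(S,K)$ with $z\in S$, when it exists;
2. for every two clusters $S,S'$ containing $z$ and every $K$, the two records of a vertex $w$ minimizing $\operatorname{dep}_{S,K}(w)+\operatorname{dep}_{S',K}(w)$, when this minimum is finite;
3. the two edges at $z$ with their lengths, if $z$ is a subdivision vertex.

The label of $v$ contains the tables of all $z\in\operatorname{Port}(v)$. Its size is small.

The decoder builds a graph $H$ from the labels of $F\cup\{s,t\}$. Each record whose set $K$ avoids $F$ gives an edge $wc_S$ of the recorded length. Each stored edge of $G$ with no endpoint in $F$ is also included. The answer is $\operatorname{dist}_H(s,t)$.

Every edge of $H$ represents a path of the same length in $G-F$, so the answer is never too small.

### 4.2 Proof of Theorem 1

Call the vertices of $\operatorname{Port}(F)\cup\{s,t\}$ **waypoints**. The decoder has the table of every waypoint, including every vertex of $F$.

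Split the fixed shortest $s$–$t$ path in $G-F$ at its waypoints. Let $Q$ be a resulting subpath, from $u$ to $v$. It suffices to show
$$\operatorname{dist}_H(u,v)\le52\kappa\,\ell(Q). \tag{3}$$
If $Q$ is a single edge, one of its endpoints is a subdivision vertex, so the edge is in $H$. Assume that $Q$ has an interior vertex.

**Blocks.** Call a subpath *clear* if it lies in a cell that avoids $F$. Every single vertex of $Q$ is clear.

Scan the interior of $Q$, repeatedly cutting off the shortest remaining prefix that is not clear. This gives blocks $U_1,\dots,U_p$, with $p\ge0$, and a remainder that is clear or empty. Let $U_0=\{u\}$, and let $U_{p+1}$ be the remainder together with $v$.

Every block is covered by at most two cells that avoid $F$: one for its last vertex and one for the rest. Each of $U_1,\dots,U_p$ has at least two vertices.

**Windows.** For $0\le j\le p$, let $X_j$ be the subpath on $U_j\cup U_{j+1}$. Each $X_j$ has at least three vertices, and each edge of $Q$ lies in at most two of these windows.

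Apply Proposition 5 to $X_j$. It gives a cluster $S_j\supseteq X_j$ with center $c_j$, and a spoke $Z_j$ in $S_j$ whose origin is interior to $X_j$. The origin is then interior to $Q$, so it is not a waypoint. By (2), $Z_j$ avoids $F$.

If $K\supseteq X_j\cup Z_j$, then walking along $X_j$ and then $Z_j$ shows that
$$\operatorname{dep}_{S_j,K}(w)\le13\kappa\,\ell(X_j)\qquad\text{for all }w\in X_j. \tag{4}$$

**The two ends.** Lemma 6 gives a set $K\supseteq X_0\cup Z_0$ that avoids $F$. By (4) and item 1 of the table of $u$,
$$\operatorname{dist}_H(u,c_0)\le13\kappa\,\ell(X_0).$$
In the same way, $\operatorname{dist}_H(c_p,v)\le13\kappa\,\ell(X_p)$.

**Consecutive centers.** Let $1\le j\le p$. The cell $S_{j-1}\cap S_j$ contains $U_j$, which is not clear. Hence this cell contains a failed vertex $x$.

The blocks $U_{j-1},U_j,U_{j+1}$ are covered by at most six cells that avoid $F$. So Lemma 6 gives a set $K$ that avoids $F$ and contains $X_{j-1}$, $X_j$, $Z_{j-1}$ and $Z_j$. Consider item 2 of the table of $x$ for $S_{j-1},S_j,K$. Any $w\in U_j$ is a candidate in that minimization, so (4) gives
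$$\operatorname{dist}_H(c_{j-1},c_j)\le13\kappa\big(\ell(X_{j-1})+\ell(X_j)\big).$$

Adding these bounds gives $\operatorname{dist}_H(u,v)\le26\kappa\sum_j\ell(X_j)\le52\kappa\,\ell(Q)$, which proves (3).

Finally, we may assume $k\le\lceil\log_2n\rceil$, since the scheme for this value serves all larger $k$. Take $\kappa$ to be a sufficiently large constant multiple of $k$. Small quantities are then at most $n^{1/k}(f\lambda)^{O(1)}$, and the stretch is $52\kappa=O(k)$. Decoding is one run of Dijkstra's algorithm on $H$. ∎

### 4.3 Routing

In forbidden-set routing, the source receives the labels of $F\cup\{s,t\}$ and writes a header. Each vertex forwards the message using only the header and its own routing table. The route must avoid $F$.

**Corollary 7.** There is a forbidden-set routing scheme for $f$ vertex and edge failures with stretch $O(k)$, whose labels, routing tables and headers have $n^{1/k}(f\log nW)^{O(1)}$ bits.

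*Proof.* For each $(S,K)$ with $c_S\in K$, fix a shortest-path tree from $c_S$ in $G[S\cap K]$. Suppressing its subdivision vertices gives a tree in the input graph. Each vertex lies in a small number of these trees. Equip each tree with the routing scheme of [TZ01], which follows tree paths using $O(\log^2n)$-bit tables and addresses.

To each record, add the name of its tree and the addresses of the first and last original vertices on its tree path. To the name of each subdivision vertex, add the endpoints and port numbers of its input edge.

The header lists the edges of a shortest $s$–$t$ path in $H$, with these data and a pointer to the current edge. Each listed edge represents a path in $G-F$. The message follows the part of that path between its first and last original vertices by tree routing. Between consecutive parts, it either stays where it is or crosses the one input edge named by the common endpoint of the two $H$-edges. The route avoids $F$ and is no longer than the path in $H$. ∎

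## 5. Stretch $2k-1+\varepsilon$

Fix $k$ and $\varepsilon$. We will choose $\kappa=\Theta(1/\varepsilon)$ in Section 5.4. Put
$$m=\lceil48k\kappa/\varepsilon\rceil,\qquad \rho_j=5^{-j},\qquad r=\frac{\rho_k}{4\kappa},\qquad M=(m+1)(2/r+2).$$
All these are constants.

### 5.1 Decomposing a shortest path

Add to $\mathcal T$ a *discrete* type, under whose metric distinct vertices are at distance $\infty$. A **probe** is a pair $(\tau,v)\in\mathcal T\times V$. Two probes of the same type $\tau$ are at their $d_\tau$-distance, and probes of different types are at distance $\infty$.

Given $F$, a set $R$ of probes is **$\rho$-far** if its distance from $\mathcal T\times F$ exceeds $\rho$.

For each non-discrete $\tau$, apply Fact 3 to $\ell_\tau$ with radius $r$. Call the resulting sets **patches**; the word "cluster" still refers only to Section 3. Assign to the probe $(\tau,v)$ a patch containing the $d_\tau$-ball of radius $r$ around $v$. For the discrete type, the patch is $\{v\}$.

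Every vertex lies in a small number of patches. A patch of type $\tau$ has $d_\tau$-diameter at most $4\kappa r=\rho_k$, so
$$\text{the patches of a $\rho_k$-far set of probes avoid }F. \tag{5}$$

For $K\in\mathcal K$, let $\operatorname{dist}_{K,R}$ denote $\ell$-distance in the subgraph induced by the union of $K$ and the patches of $R$. Concatenating paths gives
$$\operatorname{dist}_{K,R\cup R'}(a,c)\le\operatorname{dist}_{K,R}(a,b)+\operatorname{dist}_{K,R'}(b,c). \tag{6}$$

Define the small set $\operatorname{Anc}(v)=\operatorname{Port}(v)\cup\{c_S:v\in S\}$. The **anchors** of a query are the members of $\operatorname{Anc}(v)$ for $v\in F\cup\{s,t\}$.

**Lemma 8.** Suppose $s$ and $t$ are connected in $G-F$. Then there are anchors $s=a_0,a_1,\dots,a_e=t$, sets $K_i\in\mathcal K$ avoiding $F$, and 1-far sets $R_i$ of at most $M$ probes each, such that
$$\sum_{i=1}^e\operatorname{dist}_{K_i,R_i}(a_{i-1},a_i)\le(1+24\kappa/m)\operatorname{dist}_{G-F}(s,t).$$

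*Proof.* Let $P$ be the fixed shortest path. For each subpath $X$ with at least three vertices, fix $\tau,S,z$ as in Proposition 5. Call $X$ *exposed* if $d_\tau(X,F)\le1$. Subpaths with at most two vertices are not exposed.

Any subpath $X$ that is not exposed is covered by the patches of a 1-far set of at most $2/r+1$ probes. If it has at most two vertices, use discrete probes. Otherwise, place a probe of type $\tau$ at its first vertex. Then place another whenever the $\ell_\tau$-length travelled since the last probe exceeds $r$. The count follows from $\ell_\tau(X)\le2$.

Repeatedly cut the shortest exposed prefix off $P$. This gives exposed blocks $U_1,\dots,U_p$ and a final block that is not exposed and may be empty. An exposed block without its last vertex is not exposed. Using a discrete probe for that last vertex, every block is covered by the patches of a 1-far set of at most $2/r+2$ probes.

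Choose a residue class modulo $m$ for which the blocks $U_j$ with $j\le p$ in that class have total length at most $\ell(P)/m$. For each chosen block $U_j$, with its $S$ and $z$, define an anchor as follows.

* If $z\in\operatorname{Port}(F)$, use $z$ itself.
* Otherwise use $c_S$. Since $U_j$ is exposed, $S$ contains a failed vertex by Proposition 5(a), so $c_S$ is an anchor. The spoke from $z$ to $c_S$ avoids $F$ by (2), and has length at most $12\kappa\ell(U_j)$.

Follow $P$, going out and back along each of these spokes. This walk visits the chosen anchors in order and has length at most $(1+24\kappa/m)\ell(P)$.

Between consecutive anchors, including $s$ and $t$, the walk uses at most two spokes and parts of at most $m+1$ blocks. Lemma 6 gives a set $K_i$ that contains the spokes and avoids $F$. Let $R_i$ consist of the probes of those blocks. ∎

### 5.2 Representative sets in a metric space

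The next lemma lets us store few probe sets. Its bound does not depend on the size of the space.

**Lemma 9.** Let $h,q\ge1$ be integers and $\rho>0$. Consider a finite family of items, each having a weight and a set of at most $h$ points in a metric space, where infinite distances are allowed. One can select at most
$$\Gamma=2(q+1)\big(h(q+1)\big)^h$$
items with the following property. For every set $Y$ of at most $q$ points, and every item at distance greater than $5\rho$ from $Y$, some selected item of no larger weight is at distance greater than $\rho$ from $Y$. The time is polynomial in $\Gamma$ and the input size.

*Proof.* We build a search tree. Each node carries a point set $Z$, which is empty at the root. At a node, call a point *free* if it is within distance $2\rho$ of $Z$, and *bound* otherwise.

At each node, pick up to $q+1$ items greedily. An item not yet picked at this node is *eligible* if each of its bound points is at distance greater than $2\rho$ from all bound points of the items already picked there. Always pick a lightest eligible item, and stop early if there is none.

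If the node has depth less than $h$, create a child carrying $Z\cup\{x\}$ for each bound point $x$ of a picked item. Select all items picked at any node. Each node has at most $h(q+1)$ children, so at most $\Gamma$ items are selected.

Now fix $Y$ and an item whose point set $R$ is at distance greater than $5\rho$ from $Y$. Call a node of depth $d$ *good* if its set $Z$ is at distance greater than $3\rho$ from $Y$, and at least $d$ points of $R$ are free there. The root is good. Take a deepest good node.

Suppose a bound point $x'\in R$ is within $2\rho$ of a bound point $x$ of a picked item. Then $d<|R|\le h$, so the child carrying $Z\cup\{x\}$ exists. The point $x$ is at distance greater than $3\rho$ from $Y$, and $x'$ becomes free in the child. So the child is good, a contradiction.

Hence our item stays eligible at this node until it is picked. If it is picked, we are done. Otherwise, $q+1$ items of no larger weight are picked. All their free points are at distance greater than $\rho$ from $Y$. By the eligibility rule, each point of $Y$ is within $\rho$ of bound points of at most one of these items. So one of the $q+1$ items is at distance greater than $\rho$ from $Y$. ∎

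We use Lemma 9 on probes, with $h=kM$, $q=f|\mathcal T|$ and $Y=\mathcal T\times F$. Thus
$$\Gamma=O_{k,\varepsilon}\big((f\lambda)^{O(kM)}\big).$$
It is essential here that $|\mathcal T|$, unlike a general small quantity, contains no factor $N^{1/\kappa}$.

### 5.3 Bunches and pivots

Let $V_0$ be the set of the $n$ original vertices. For $0\le j\le k-2$, form $V_{j+1}$ by keeping each member of $V_j$ independently with probability $n^{-1/k}$. For a sufficiently large absolute constant $C_0$, put
$$\theta=\lceil C_0f\log(kN|\mathcal K|)\rceil,\qquad\beta=\lceil\theta n^{1/k}\rceil .$$

Fix $K\in\mathcal K$, $b\in V$ and $0\le j<k$. A **$(K,b,j)$-item** is a pair $(R,c)$ such that $R$ is a set of at most $(j+1)M$ probes, the *target* $c$ lies in $V_j$, and the *weight* $\operatorname{dist}_{K,R}(b,c)$ is finite. The item is $\rho$-far if $R$ is.

To **compress** a family of these items, apply Lemma 9 with $\rho=\rho_{j+1}$. For every $F$ and every $\rho_j$-far item of the family, the result contains a $\rho_{j+1}$-far item of no larger weight.

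The **bunch** $B_j^K(b)$ is built as follows. Start with all $(K,b,j)$-items and perform $\beta$ passes. In each pass:

1. compress the remaining family;
2. add the targets of the selected items to the bunch;
3. delete every item having one of these targets.

Thus $|B_j^K(b)|\le\beta\Gamma$.

The **pivot set** $\operatorname{Piv}^K(b)$ contains $B_j^K(b)\cap V_{j+1}$ for every $j\le k-2$. It also contains $b$ if $b$ is original, and the two neighbors of $b$ otherwise.

**Lemma 10.** With high probability, all pivot sets have size $O(k\theta\Gamma)$, and the following holds for all $K,b,j,F$. If $(R,c)$ is a $\rho_j$-far $(K,b,j)$-item with $c\notin B_j^K(b)$, then $j\le k-2$, and there is a $\rho_{j+1}$-far $(K,b,j)$-item of no larger weight whose target lies in $B_j^K(b)\cap V_{j+1}$.

*Proof.* Fix $K,b,j,F,c$, and condition on $V_j$. This determines the bunch. It suffices to treat a lightest $\rho_j$-far item with target $c$.

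If $c\notin B_j^K(b)$, this item survives all $\beta$ passes. Each pass therefore selects a $\rho_{j+1}$-far item of no larger weight. These $\beta$ items have distinct targets, all different from $c$.

For $j=k-1$, this requires $|V_{k-1}|>\beta$. Since $\mathbb E|V_{k-1}|=n^{1/k}$, a Chernoff bound shows that this event has probability at most $2^{-\theta}$.

For $j\le k-2$, the set $V_{j+1}$ misses all $\beta$ targets with probability at most $(1-n^{-1/k})^\beta\le e^{-\theta}$. Take a union bound over the at most $k|\mathcal K|N^{2f+2}$ choices of $K,b,j,F,c$.

Finally, given $V_j$, the size of $B_j^K(b)\cap V_{j+1}$ is binomial with mean at most $2\theta\Gamma$. It exceeds $12\theta\Gamma$ with probability at most $2^{-\theta}$. Another union bound finishes the proof. ∎

### 5.4 Proof of Theorem 2

**Labels.** Besides its name and its bits for $\mathcal K$, the label of $v$ lists the names of the patches containing $v$. For every $a\in\operatorname{Anc}(v)$ and every $K\in\mathcal K$, it also stores:

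* the set $\operatorname{Piv}^K(a)$;
* a sorted dictionary that maps each pair $(j,c)$ with $c\in B_j^K(a)$ to the compression of the family of all $(K,a,j)$-items with target $c$.

An item is stored as its weight and the names of its at most $kM$ patches.

**Decoder.** Call a stored item *usable* if its set $K$ and all its patches avoid $F$. The labels of $F$ suffice to test this.

The decoder builds a graph $H$ on the anchors. It considers each pair of anchors $a,b$, each $K$ avoiding $F$, each $c\in\operatorname{Piv}^K(a)\cup\operatorname{Piv}^K(b)$, and each $j$. It looks up $(j,c)$ in both dictionaries. If both entries contain a usable item, it adds an edge $ab$ whose length is the sum of the two least usable weights. The answer is $\operatorname{dist}_H(s,t)$.

Every edge of $H$ represents a walk in $G-F$, so the answer is never too small.

**Stretch.** Let $a\ne b$ be anchors, let $K$ avoid $F$, and let $R$ be a 1-far set of at most $M$ probes with $L=\operatorname{dist}_{K,R}(a,b)<\infty$. We claim that
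$$\operatorname{dist}_H(a,b)\le(2k-1)L. \tag{7}$$

We maintain the following invariant for $j=0,1,\dots$.

> Some $c_j\in\operatorname{Piv}^K(a)\cup\operatorname{Piv}^K(b)$ is the target of a $\rho_j$-far $(K,a,j)$-item and of a $\rho_j$-far $(K,b,j)$-item. Each has weight at most $(j+1)L$, and the two weights sum to at most $(2j+1)L$.

For $j=0$, let $c_0$ be the first original vertex on an $a$–$b$ path realizing $L$. It is $a$ itself if $a$ is original, and a neighbor of $a$ otherwise, so $c_0\in\operatorname{Piv}^K(a)$. Use $(R,c_0)$ for both items.

Suppose the invariant holds for $j$. If $c_j\in B_j^K(a)\cap B_j^K(b)$, then both dictionaries contain $\rho_{j+1}$-far items with target $c_j$ and no larger weights. Since $j+1\le k$, these items are usable by (5). So $H$ has an edge $ab$ of length at most $(2j+1)L$, and (7) follows.

Otherwise, assume by symmetry that $c_j\notin B_j^K(b)$. By Lemma 10, $j\le k-2$, and there is a $\rho_{j+1}$-far $(K,b,j)$-item $(R',c_{j+1})$ of weight at most $(j+1)L$ with
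$$c_{j+1}\in V_{j+1}\cap\operatorname{Piv}^K(b).$$
This is also a $(K,b,j+1)$-item. By (6), $(R\cup R',c_{j+1})$ is a $\rho_{j+1}$-far $(K,a,j+1)$-item of weight at most $(j+2)L$. So the invariant holds for $j+1$.

The second case cannot occur at $j=k-1$, which proves (7).

Applying (7) to the consecutive anchors of Lemma 8 bounds the stretch by
$$(2k-1)(1+24\kappa/m)\le2k-1+\varepsilon .$$

**Size and time.** A label contains a small number of dictionaries. Each has at most $k\beta\Gamma$ entries, and each entry has at most $\Gamma$ items. For an absolute constant $C_1$, the label size is therefore
$$O_{k,\varepsilon}\big(n^{1/k}\,N^{C_1/\kappa}\,(f\lambda)^{O(kM)}\big).$$

The decoder considers a small number of triples $(a,b,K)$. For each it makes $O(k^2\theta\Gamma)$ dictionary lookups and reads at most $\Gamma$ items per lookup. Its time obeys the same bound without the factor $n^{1/k}$, after enlarging $C_1$ if necessary.

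Choose $\kappa=\lceil2C_1/\varepsilon\rceil$. Then $N^{C_1/\kappa}\le n^\varepsilon$ and $kM=O(5^kk^2/\varepsilon^3)$, which gives the stated bounds. Since $kM$ is a constant, all items can be enumerated and weighted in polynomial time. Hence the whole construction takes polynomial time. ∎
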